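\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Stable nonlocal minimal surfaces with many components]{Stable nonlocal minimal surfaces with many connected components: optimal bounds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable $s$-minimal surface in the unit ball of $\R^n$ has at most $C_n(1-s)^{-1/2}$ connected components meeting $B_{1/2}$, for every $n\ge2$ and with no smoothness assumption. Hence a recent construction of De Gaspari, Dipierro, Savin and Valdinoci has the optimal order in all dimensions.

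We also strengthen that construction. Strict stability is not needed, and the surface obtained is a smooth graph over the classical one. For sheets that follow the leaves of a minimal foliation with spacing $h$, we find the sharp range of $s$. The threshold is $1-s\sim\Lambda h^2/\pi^2$, where $\Lambda$ is a weighted first eigenvalue of the Jacobi operator.
\end{abstract}
\maketitle

\section{Introduction}
When $s$ is close to $1$, a stable $s$-minimal surface may consist of many nearly parallel sheets. Each sheet resists bending with a stiffness of order $(1-s)^{-1}$, while neighboring sheets at distance $d$ destabilize each other with a strength of order $d^{-2}$. This suggests that about $(1-s)^{-1/2}$ sheets fit in the unit ball.

De Gaspari, Dipierro, Savin and Valdinoci \cite{DDSV} produced this many components near classical minimal hypersurfaces. They noted that the order is optimal for $n=2,3$, and suggested that it may be so for all $n$. We answer the following two questions.

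\begin{question}
Is $(1-s)^{-1/2}$ the maximal order of the number of components in every dimension?
\end{question}
\begin{question}
Can one prescribe the sheets exactly, and what is the sharp range of $s$ when they are numerous?
\end{question}

\subsection{Classical minimal surfaces}
Let $\Sigma$ be a smooth minimal hypersurface with unit normal $\nu$ and second fundamental form $A$. It is \emph{stable} if the Jacobi operator $\cL=-\Delta_\Sigma-|A|^2$ is nonnegative. We call $\Sigma$ \emph{$\delta$-separated} if $(x,t)\mapsto x+t\nu(x)$ is injective on $\Sigma\times(-\delta,\delta)$. The \emph{normal graph} of a function $f$ is the set of points $x+f(x)\nu(x)$.

A \emph{minimal foliation} of a bounded open set $\Omega$ is given by $u\in C^\infty(\Omega)$ with $\nabla u\ne0$ and minimal level sets. We put $\rho=|\nabla u|$ and $N=\nabla u/\rho$, write $\nabla^T$ for the gradient along the leaves, and define
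\begin{equation}\label{Lambda}
\Lambda=\inf_{0\not\equiv\phi\in C_c^\infty(\Omega)}\frac{\int_\Omega\rho\,(|\nabla^T\phi|^2-|A|^2\phi^2)\,dx}{\int_\Omega\rho^3\phi^2\,dx}.
\end{equation}
Since $1/\rho$ is a positive Jacobi field on each leaf, $\Lambda\ge0$.

\subsection{Nonlocal minimal surfaces}
Throughout, $n\ge2$, $s\in[1/2,1)$, and $\omega$ is the volume of the unit ball of $\R^{n-1}$. Let $k_s(x,y)=|x-y|^{-n-s}$ and $L(D,D')=\iint_{D\times D'}k_s$. The $s$-perimeter and the $s$-mean curvature of \cite{CRS} are
\[
\Per_s(E,\Omega)=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}k_s,\qquad H_s[E](x)=\mathrm{p.v.}\int_{\R^n}(1-2\chi_E(y))\,k_s(x,y)\,dy.
\]
The boundary $\partial E$ consists of the points near which neither $E$ nor $E^c$ is null, and $\partial^*E$ is the reduced boundary. We write $\sigma$ for surface measure and $\nu$ for the outer normal. The translation estimate for $BV$ functions gives, for bounded $U\Subset U'$,
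\begin{equation}\label{interp}
\Per_s(E,U)\le\frac{C}{1-s}\big(1+\Per(E,U')\big).
\end{equation}

Let $\Phi_t$ be the flow of $X\in C_c^\infty(\Omega;\R^n)$ and $E_t=\Phi_t(E)$. Following \cite{CSV}, we call $E$ \emph{stable} in $\Omega$ if $\Per_s(E,\Omega)<\infty$ and, for every such $X$,
\begin{equation}\label{stable}
\liminf_{t\to0}\frac{\Per_s(E\cup E_t,\Omega)-\Per_s(E,\Omega)}{t^2}\ge0,\qquad \liminf_{t\to0}\frac{\Per_s(E\cap E_t,\Omega)-\Per_s(E,\Omega)}{t^2}\ge0.
\end{equation}
For $C^2$ boundaries this is equivalent to the usual conditions on the first and second variation \cite[Remark~3.2]{CCS1}. It also holds for the constrained minimizers built in \cite{DDSV}.

We recall three facts. First, with $J_t=\det D\Phi_t$, a change of variables gives
\begin{equation}\label{change}
\Per_s(E_t,\Omega)-\Per_s(E,\Omega)=\iint_{E\times E^c}(G_t-1)k_s,\qquad G_t=J_t(x)J_t(y)\frac{|x-y|^{n+s}}{|\Phi_tx-\Phi_ty|^{n+s}}.
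\end{equation}
This is smooth in $t$. Its second derivative $S_E(X)$ at $t=0$ satisfies, with $C_X$ independent of $s$,
\begin{equation}\label{Sbound}
|S_E(X)|\le C_X\Per_s(E,U)\qquad\text{whenever }\spt X\subset U.
\end{equation}
Second, $\Per_s(E\cup E_t)+\Per_s(E\cap E_t)+2L(E_t\setminus E,E\setminus E_t)=\Per_s(E)+\Per_s(E_t)$, all perimeters being relative to $\Omega$. So a stable set has zero first variation, and
\begin{equation}\label{cross}
0\le\limsup_{t\to0}\,4t^{-2}L(E_t\setminus E,E\setminus E_t)\le S_E(X).
\end{equation}
Third, let $E$ be stable with smooth boundary in $\Omega$, and $\spt X\subset U\Subset\Omega$. Then $S_E(X)=Q(X\cdot\nu)$, where
\begin{equation}\label{Q}
Q(v)=\iint_{(\partial E\cap U)^2}(v(x)-v(y))^2k_s\,d\sigma\,d\sigma+\int_{\partial E\cap U}b\,v^2\,d\sigma
\end{equation}
and $b$ is a locally bounded function independent of $v$. See \cite{DPW,FFMMM}, and \cite[Section~3]{CDSV} for the localization; the part of $E$ outside $U$ only affects $b$. By approximation, $Q(v)\ge0$ for all Lipschitz $v$ with compact support in $U$.

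\subsection{Statement of the main results}
We begin with the construction.

\begin{theorem}\label{T:exist}
For every $M>0$ there are $c,C>0$, depending only on $n$ and $M$, with the following property. Let $\Sigma=\partial E\cap B_2$ be a smooth, stable, $\delta$-separated minimal hypersurface, with $\delta\in(0,1]$. Assume that $|A|\le M$ and that each component of $\Sigma$ has area at most $M$.

If $1-s\le c\delta^2$, there are a set $F$, stable in $B_{3/2}$, and a smooth function $f$ on $\Sigma\cap B_{3/2}$ with
\[
|f|\le C(1-s)/\delta<\delta,\qquad|\nabla f|\le C,
\]
whose normal graph is contained in $\partial F$ and coincides with $\partial F$ in $B_1$.
\end{theorem}

Thus exactly one smooth sheet lies over each component. The converse bound holds in all dimensions.

\begin{theorem}\label{T:upper}
Let $n\ge2$, $s\in[1/2,1)$, and let $E$ be stable in $B_1\subset\R^n$. If $k$ is the number of connected components of $\partial E\cap B_1$ that meet $B_{1/2}$, then
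\[
k+\Per(E,B_{3/4})\le\frac{C_n}{\sqrt{1-s}}.
\]
\end{theorem}

Both quantities on the left can attain this order, by part (a) of the next result.

\begin{corollary}\label{C}
\emph{(a)} For every integer $1\le k\le c_n(1-s)^{-1/2}$ there is a set $F$, stable in $B_1$, such that $\partial F\cap B_1$ is smooth and has exactly $k$ components, all meeting $B_{1/2}$.

\emph{(b)} Let $\Sigma$ be a smooth, properly embedded, stable minimal hypersurface in $B_2$, and let $1\le k\le c_\Sigma(1-s)^{-1/2}$. Then there is a set $F$, stable in $B_1$, whose boundary coincides in $B_1$ with $k$ disjoint smooth copies of $\Sigma\cap B_{3/2}$, all within distance $C_\Sigma k\sqrt{1-s}$ of $\Sigma$.
\end{corollary}

To state the sharp threshold, fix a minimal foliation of $\Omega$ and a sequence $h_j\to0^+$. We say that sets $F_j$ \emph{fill the foliation} in $U\subset\Omega$ if their boundaries are smooth in $U$ and
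\begin{equation}\label{fill}
h_j\int_{\partial F_j}g(x,\nu)\,d\sigma\longrightarrow\int_Ug(x,N)\,\rho\,dx
\end{equation}
for every $g\in C_c(U\times\Sph)$ that is even in the second variable. In other words, $\partial F_j$ is distributed, as a varifold, like $\Sigma_j=\{u\in h_j\Z\}$.

\begin{theorem}\label{T:sharp}
Let $s_j\to1$ and $\beta=\limsup_j(1-s_j)/h_j^2$.

\emph{(i)} If $\beta<\Lambda/\pi^2$, then for every $U\Subset\Omega$ and all large $j$ there are sets $F_j$, stable for $\Per_{s_j}$ in $U$, that fill the foliation in $U$. In $U$, the boundary $\partial F_j$ is a smooth normal graph over $\Sigma_j$ of height $o(h_j)$.

\emph{(ii)} If sets $F_j$ are stable for $\Per_{s_j}$ in $\Omega$ and fill the foliation in $\Omega$, then $\beta\le\Lambda/\pi^2$.
\end{theorem}

Since $\Lambda$ is the infimum of the corresponding quantities for $U\Subset\Omega$, part (i) is false whenever $\beta>\Lambda/\pi^2$. In (ii) the sheets need not be graphs or evenly spaced.

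\subsection{Comparison with previous results}
The main theorem of \cite{DDSV} starts from a strictly stable $\Sigma$ with $k$ components. It gives a stable set with at least $k$ components when $1-s$ is at most a constant times the squared separation. That constant depends on the first eigenvalue of $\cL$ and on the reach of the individual components. The reach controls their area, and we may take for $\delta$ the minimum of $1$, this reach and the separation. So Theorem~\ref{T:exist} covers the same range, removes the dependence on the eigenvalue, and identifies the surface. We keep the idea, used in \cite{DDSV}, of minimizing between barriers. The comparison step uses the calibration of Cabr\'e \cite{Cab}; see also \cite{Pag}.

Earlier upper bounds on the number of sheets come from pointwise separation estimates. These hold for $C^2$ stable sets when $n\le3$ \cite{CDSV}, and were recently proved for graphical sheets when $n\le7$ \cite{DSTV}. This route ends at $n=8$, where there are stable cones whose two sheets meet at the vertex \cite{DPW,DSTV}. In general dimension, the best perimeter bound we know of is $C/(1-s)$ \cite{CSV,CCS1}. We improve it by localizing the argument of \cite{CSV} to small cubes. We then bound from below the area of each isolated part of $E$. This does not follow from density estimates for the whole set, such as those in \cite{KT}. It uses the idea behind Earnshaw's theorem in electrostatics, the monotonicity formula of \cite{CRS}, and a covering argument in the style of \cite{MS}.

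The stability of periodic slabs of width $C\sqrt{1-s}$, for large $C$, was observed in \cite[Remark~2.3]{CCS2}. The interaction law between sheets goes back to \cite{DPW}, and limits of second variations as $s\to1$ appear in \cite{Flo}. To our knowledge, the threshold in Theorem~\ref{T:sharp} is new even for parallel hyperplanes.

We do not determine the best constant $C_n$ in Theorem~\ref{T:upper}. We also do not treat singular sets known only to satisfy $S_E\ge0$ at a critical point; whether they satisfy \eqref{stable} is a question raised in \cite{CCS1}.

\subsection{Organization of the paper}
Sections~\ref{S:exist}, \ref{S:upper} and~\ref{S:sharp} contain the proofs of Theorems~\ref{T:exist}, \ref{T:upper} and~\ref{T:sharp}. The Appendix treats hyperplanes and proves Corollary~\ref{C}.

\section{Construction of smooth sheets and Proof of Theorem~\ref{T:exist}}\label{S:exist}

\subsection{Nonlocal curvature of normal graphs}
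Fix bounded open sets $\Omega_0\Subset\Omega_1\Subset\Omega_2$. Let $\Sigma=\partial E\cap\Omega_2$ be smooth, minimal and $\delta$-separated, with $|A|\le M$. Let $\phi\in C^\infty(\Sigma)$ satisfy $\phi\ge1/M$ and $\|\phi\|_{C^3}\le M$. Constants now depend only on $n$, $M$ and the sets $\Omega_i$.

By interior estimates there is a small $r_0$ such that, near $\overline{\Omega_1}$, each sheet of $\Sigma$ is a graph with uniformly bounded derivatives at scale $10r_0$. Multiplying $\delta$ by a constant, we assume that $\delta$ is much smaller than $r_0$.

If $y$ lies within distance $2r_0$ of $\Omega_1$ and $y=x+t\nu(x)$ with $x\in\Sigma$ and $|t|<\delta$, set $\vartheta(y)=t/\phi(x)$. At all other points set $\vartheta=-\infty$ on $E$ and $\vartheta=+\infty$ on $E^c$. For $|\tau|\le\delta/(4M)$ let $E^\tau=\{\vartheta<\tau\}$. Near $\overline{\Omega_1}$, its boundary is the normal graph of $\tau\phi$.

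\begin{lemma}\label{L:exp}
Let $p=x+\tau\phi(x)\nu(x)\in\Omega_1$, and let $G$ be the part of $B_{r_0}(p)$ below the sheet of $\partial E^\tau$ through $p$. Then $G=E^\tau$ in $B_{\delta/2}(p)$, and
\begin{equation}\label{exp}
H_s[E^\tau](p)=\frac{\omega}{1-s}\big(\tau\cL\phi(x)+O(\tau^2)\big)+2\int_{B_{r_0}(p)}(\chi_G-\chi_{E^\tau})(y)\,k_s(p,y)\,dy+O(1).
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from $\delta$-separation. The sheet has mean curvature $H=\tau\cL\phi(x)+O(\tau^2)$ at $p$; see for instance \cite[Proposition~2.3]{DDSV}. By \cite[Lemma~9]{CV}, the principal value of $\int_{B_{r_0}(p)}(1-2\chi_G)k_s(p,\cdot)$ is $\omega H/(1-s)+O(1)$. The complement of $B_{r_0}(p)$ contributes $O(1)$.
\end{proof}

\subsection{Minimization between barriers}
We use the following regularity theorem. There is $\varepsilon_\flat>0$, depending only on $n$, such that if $F$ minimizes $\Per_s$ in $B_1$, $0\in\partial F$ and $\partial F\cap B_1\subset\{|y\cdot e|\le\varepsilon_\flat\}$ for a unit vector $e$, then $\partial F\cap B_{1/2}$ is a smooth graph in the direction $e$. The $C^{1,\alpha}$ statement is \cite[Theorem~1]{CV}, and smoothness follows from \cite{FV}.

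\begin{proposition}\label{P:barrier}
There is $\theta>0$ with the following property. Let $0<\tau_1\le\theta\tau_0$ and $\tau_0\le\theta\delta$. Assume that $\tau H_s[E^\tau]>0$ on $\partial E^\tau\cap\Omega_1$ whenever $\tau_1\le|\tau|\le\tau_0$.

Then there is a set $F$, stable in $\Omega_1$, with $E^{-\tau_1}\subset F\subset E^{\tau_1}$. For $x\in\Sigma\cap\Omega_0$, the segment $\{x+t\nu(x):|t|<\delta\}$ meets $\partial F$ at exactly one point $x+f(x)\nu(x)$. The function $f$ is smooth, $|f|\le M\tau_1$, and $|\nabla f|\le C$.
\end{proposition}
\begin{proof}
By the direct method, let $F$ minimize $\Per_s(\cdot,\Omega_1)$ among the sets that agree with $E$ outside $\Omega_1$ and lie between $E^{-\tau_0}$ and $E^{\tau_0}$. Put $D=F\setminus E^{\tau_1}\subset\Omega_1$. The set $F\setminus D$ is admissible, so $L(D,F^c)-L(D,F\setminus D)\le0$, both terms being finite.

Let $\zeta(x,y)=\operatorname{sign}(\vartheta(y)-\vartheta(x))$. It is antisymmetric, is at most $1$, and equals $-1$ on $D\times(F\setminus D)$. Hence, for the truncated kernel $k_s^r=k_s\chi_{\{|x-y|>r\}}$,
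\[
\iint_{D\times F^c}k^r_s-\iint_{D\times(F\setminus D)}k^r_s\ge\int_D\int_{\R^n}\zeta(x,y)k_s^r(x,y)\,dy\,dx.
\]
As $r\to0$, the inner integral converges uniformly to $H_s[E^{\vartheta(x)}](x)>0$. Thus $|D|=0$. Symmetrically, $E^{-\tau_1}\subset F$. It follows that the sets $F\cup F_t$ and $F\cap F_t$ in \eqref{stable} are admissible for small $t$, so $F$ is stable in $\Omega_1$.

Fix $x\in\Sigma\cap\Omega_0$. Its normal segment meets $\partial F$, and only within distance $M\tau_1$ of $x$. Let $p$ be such a point and $r=\tau_0/(4M)$. For small $\theta$, the ball $B_r(p)$ lies in $\Omega_1\cap\{|\vartheta|<\tau_0\}$, so $F$ is a minimizer there. On $\partial F\cap B_r(p)$ we have
\[
|(y-p)\cdot\nu(x)|\le C(\tau_1+r^2)\le\varepsilon_\flat r/2.
\]
Therefore $\partial F\cap B_{r/2}(p)$ is a smooth graph in every direction $e$ with $|e-\nu(x)|\le\varepsilon_\flat/2$. In particular $p$ is unique. Moreover the normal $\nu_F(p)$ is orthogonal to none of these directions, so $|\nu_F(p)\cdot\nu(x)|\ge c$. The implicit function theorem concludes the proof.
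\end{proof}

\subsection{Conclusion of the Proof of Theorem~\ref{T:exist}}
Take $\Omega_0=B_{3/2}$, $\Omega_1=B_{7/4}$ and $\Omega_2=B_{15/8}$. By stability there is $w>0$ with $\cL w=0$ on $\Sigma$ \cite{FCS}. The Harnack and Schauder estimates bound the derivatives of $\log w$ near $\Sigma\cap\overline{\Omega_2}$. By the area bound, each component of $\Sigma\cap\Omega_2$ is covered by a bounded number of intrinsic discs of a fixed small radius. Normalizing on each of these components, we may thus assume $1\le w\le C$.

Let $\phi=w\,(2e^{4a}-e^{a|x|^2})$, and let $x^T$ be the tangential part of $x$. Since $\Delta_\Sigma|x|^2=2(n-1)$,
\[
\cL\phi=we^{a|x|^2}\big(2a(n-1)+4a^2|x^T|^2+4a\nabla\log w\cdot x^T\big)\ge we^{a|x|^2}\big(2a(n-1)-|\nabla\log w|^2\big)\ge1
\]
for a large constant $a$. The integral in \eqref{exp} is at most $C\delta^{-s}\le C/\delta$ in absolute value. So, for $|\tau|\le\tau_0=\theta\delta$ and $\theta$ small,
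\[
\operatorname{sign}(\tau)\,H_s[E^\tau]\ge\frac{\omega|\tau|}{2(1-s)}-\frac C\delta.
\]
This is positive for $|\tau|\ge\tau_1=C'(1-s)/\delta$, with $C'$ large. If $1-s\le c\delta^2$, then $\tau_1\le\theta\tau_0$, and Proposition~\ref{P:barrier} gives the theorem. \qed

\smallskip
The same proof works with any three increasing radii in place of $1$, $3/2$ and $2$.

\section{Counting the components and Proof of Theorem~\ref{T:upper}}\label{S:upper}
In this section constants depend only on $n$.

\subsection{The optimal perimeter estimate}
\begin{proposition}\label{P:per}
If $E$ is stable in $B_{2r}(x)$, then $\Per(E,B_r(x))\le Cr^{n-1}(1-s)^{-1/2}$.
\end{proposition}
\begin{proof}
Suppose first that $E$ is stable in $B_4$, and let $P=\Per_s(E,B_3)$. Take $X=\eta e$, where $|e|=1$ and $\eta\in C_c^\infty(B_3)$ equals $1$ on $B_2$. Cover $B_1$ with at most $C\varrho^{-n}$ disjoint cubes $q\subset B_{3/2}$ of side $\varrho=\sqrt{1-s}/(2\sqrt n)$. For small $t$ we have $E_t=E+te$ in these cubes. Put $a_q=|q\cap(E_t\setminus E)|$ and $b_q=|q\cap(E\setminus E_t)|$. Then $|a_q-b_q|\le C|t|\varrho^{n-1}$. By \eqref{cross} and \eqref{Sbound},
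\[
\sum_qa_qb_q\le C\varrho^{n+s}L(E_t\setminus E,E\setminus E_t)\le C\varrho^{n+s}t^2(P+o(1)).
\]
We sum the inequality $a_q+b_q\le|a_q-b_q|+2\sqrt{a_qb_q}$, use Cauchy--Schwarz, divide by $|t|$, and let $t\to0$. As $e$ is arbitrary,
\[
\Per(E,B_1)\le C\big(\varrho^{-1}+\varrho^{s/2}P^{1/2}\big).
\]
In particular, stable sets have locally finite perimeter. Since $\varrho^s\le C\sqrt{1-s}$, inequality \eqref{interp} and Young's inequality give, for every $\theta>0$,
\begin{equation}\label{absorb}
\Per(E,B_1)\le\theta\Per(E,B_4)+C_\theta(1-s)^{-1/2}.
\end{equation}

Now let $E$ be as in the statement, and $R<2r$. Let $T<\infty$ be the supremum of $\Per(E,B_t(y))$ over the balls with $B_{2t}(y)\subset B_R(x)$. Cover such a ball by $C$ balls $B_{t/8}(y_i)$ centered in it. Each $B_{t/2}(y_i)$ is again admissible, so the rescaled form of \eqref{absorb} gives $T\le C\theta T+CC_\theta r^{n-1}(1-s)^{-1/2}$. Choose $\theta$ small and let $R\to2r$.
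\end{proof}

\subsection{A density estimate for isolated pieces}
We call $K\subset E\cap B$ a \emph{piece} of $E$ in the ball $B$ if every point of $B$ has a neighborhood in which $K$ is either null or equal to $E$ up to a null set. Equivalently, the supports of $\chi_K$ and $\chi_{E\setminus K}$ do not meet in $B$. Note that $\Per(K,\cdot)\le\Per(E,\cdot)$ in $B$, and that pieces restrict to pieces in smaller balls. Set
\[
m(x,r)=r^{1-n}\Per(K,B_r(x))+r^{-n}|K\cap B_r(x)|.
\]

\begin{proposition}\label{P:dens}
There is $c_0>0$ such that, if $E$ is stable in $B_r(x)$, $K$ is a piece of $E$ in $B_r(x)$, and $x\in\partial^*K$, then $m(x,r)>c_0$.
\end{proposition}
\begin{proof}
It suffices to prove that, for a piece $K$ in $B_1$,
\begin{equation}\label{decay}
m:=m(0,1)\le c_0\quad\Longrightarrow\quad m(0,1/4)\le m/2.
\end{equation}
Indeed, if $m(x,r)\le c_0$, scaling and iteration give $m(x,4^{-i}r)\to0$, which is impossible at a point of $\partial^*K$.

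The relative isoperimetric inequality gives $4^n|K|\le Cm^{n/(n-1)}\le m/4$ for small $c_0$. Writing $\mu=\Per(K,\cdot)$, we may therefore assume that
\begin{equation}\label{doubling}
\mu(B_{1/4})>4^{-n}m,
\end{equation}
and it remains to show that this forces $m\ge c$, with $c$ independent of $c_0$. By the trace inequality, $\Per(K,\R^n)\le Cm$. Since $|K\triangle(K+z)|\le Cm\min\{|z|,1\}$, we obtain
\begin{equation}\label{PsK}
\Per_s(K):=L(K,K^c)\le\frac{Cm}{1-s}.
\end{equation}

\emph{Step 1: moving the piece alone.} Define
\[
V(x)=2\int_{E\setminus K}|x-y|^{-n-s}\,dy,\qquad W(x)=\int_{E\setminus K}|x-y|^{-n-s-2}\,dy.
\]
These functions are smooth near $B_1\cap\spt\chi_K$, and there
\begin{equation}\label{VW}
\Delta V=2(n+s)(s+2)W,\qquad|\nabla V|^2\le CVW,\qquad V\le CW^{s/(s+2)}.
\end{equation}
For the last bound, use $V\le C\varrho^{-s}+2\varrho^2W$ and optimize in $\varrho$. Also, $\int_KV\le2\Per_s(K)$.

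Given $X\in C_c^\infty(B_1;\R^n)$, multiply it by a cutoff that equals $1$ near $\spt\chi_K\cap\spt X$ and vanishes near $\spt\chi_{E\setminus K}$. For small $t$, the new flow moves $K$ by $\Phi_t$ and fixes $E\setminus K$. Along this flow the $s$-perimeter of $E$ in $B_1$ equals $\Per_s(\Phi_tK)-\int_{\Phi_tK}V$ plus a constant. Criticality and stability thus give
\begin{equation}\label{var}
\frac d{dt}\Big|_{t=0}\Per_s(\Phi_tK)=\int_K\dv(VX),\qquad\int_K\dv\big(X\dv(VX)\big)\le S_K(X)\le C_X\Per_s(K).
\end{equation}
Take $X=\eta e_i$, where $\eta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$, and sum the inequality over $i$. The integrand becomes $\eta^2\Delta V+3\eta\nabla\eta\cdot\nabla V+V\dv(\eta\nabla\eta)$, which is at least $\eta^2W-CV$ by \eqref{VW}. So the measure $\lambda=\chi_KW\,dx$ satisfies
\begin{equation}\label{earn}
\lambda(B_{1/2})\le\frac{Cm}{1-s}.
\end{equation}

\emph{Step 2: choice of a point.} Consider the points $x\in B_{1/4}$ such that $\lambda(B_r(x))>\frac T{1-s}\mu(B_{5r}(x))$ for some $r\le1/20$. By Vitali's covering lemma and \eqref{earn}, they form a set of $\mu$-measure at most $Cm/T$. By \eqref{doubling}, for a large dimensional $T$ some $x\in\partial^*K\cap B_{1/4}$ is not of this kind. For this point, Proposition~\ref{P:per} gives
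\[
\kappa(r):=r^{s+2-n}\lambda(B_r(x))\le C(1-s)^{-3/2}r^{1+s}\qquad\text{for }r\le1/20.
\]
By \eqref{VW} and H\"older's inequality,
\begin{equation}\label{error}
(1-s)r^{s-n}\int_{K\cap B_r(x)}(V+r|\nabla V|)\le C(1-s)\Big(\kappa(r)^{\frac s{s+2}}+\kappa(r)^{\frac{s+1}{s+2}}\Big)\le Cr^{1/5}.
\end{equation}
The last constant is independent of $s$ because both exponents lie in $[1/5,2/3]$.

\emph{Step 3: almost monotonicity.} Let $U$ be the extension of $\chi_K$ from \cite{CS}. It minimizes $\mathcal E(U)=\int_{\R^{n+1}_+}z^{1-s}|\nabla U|^2$ among functions with the same trace, and $\Per_s(K)=c_{n,s}\mathcal E(U)$, where $c_{n,s}$ is bounded above and below for $s\in[1/2,1)$. Fix a smooth nonincreasing function $\zeta$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Write $Z=(y-x,z)$ for $(y,z)\in\R^{n+1}_+$, and set
\[
I(r)=\int\zeta(|Z|/r)z^{1-s}|\nabla U|^2,\qquad\Theta(r)=(1-s)r^{s-n}I(r).
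\]
Let $\widetilde\Phi_t$ be the flow of $\zeta(|Z|/r)Z$, and let $X$ be the restriction of this field to $\{z=0\}$. We have $c_{n,s}\mathcal E(U\circ\widetilde\Phi_t^{-1})\ge\Per_s(\Phi_tK)$, with equality at $t=0$. Hence the derivatives agree at $t=0$. Computing the first one by a change of variables and the second by \eqref{var}, we find
\[
(n-s)I-rI'+2\int\frac{|Z|}r\big|\zeta'(|Z|/r)\big|\,z^{1-s}\Big(\frac Z{|Z|}\cdot\nabla U\Big)^2=\frac1{c_{n,s}}\int_K\dv(VX).
\]
Together with \eqref{error}, this yields $r\Theta'(r)\ge-Cr^{1/5}$ for $r\le1/20$.

The blow-ups of $K$ at $x$ converge to a half-space, say $\{y_n<0\}$. By the Poisson formula, the extensions converge locally smoothly in $\{z>0\}$ to $g(y_n/z)$, where $|g'(t)|\ge c(1+t^2)^{-(1+s)/2}$. Fatou's lemma on the region $\{|y'|<1/4,\ |y_n|<z<1/4\}$ gives
\[
\liminf_{r\to0}\Theta(r)\ge c(1-s)\int_0^{1/4}z^{-s}\,dz\ge c.
\]
Hence $\Theta(r_1)\ge c/2$ for a dimensional $r_1>0$. On the other hand, $\Theta(r_1)\le Cm$ by \eqref{PsK}. This proves \eqref{decay}.
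\end{proof}

\subsection{Conclusion of the Proof of Theorem~\ref{T:upper}}
The perimeter bound follows from Proposition~\ref{P:per} by covering. Let $p_1,\dots,p_k\in B_{1/2}$ lie in distinct components of $\partial E\cap B_1$, and put $B=B_{7/8}$. In a compact metric space, distinct components are separated by sets that are both open and closed. So $\partial E\cap\overline B$ is a disjoint union of compact sets $\Gamma_1,\dots,\Gamma_k$ with $p_i\in\Gamma_i$.

Cover $B$ by balls $D\subset B$, each meeting at most one $\Gamma_i$. Define $\psi_D:D\to(\Z/2)^k$ by $\psi_D=\chi_Ee_i$ if $D$ meets $\Gamma_i$, and by $\psi_D=0$ if $D$ meets none. If two balls are of different types, their intersection is connected and misses $\partial E$, so $\chi_E$ is a.e.\ constant there. Thus all differences $\psi_D-\psi_{D'}$ are a.e.\ constant. Since $B$ is simply connected, there is $\psi:B\to(\Z/2)^k$ with $\psi-\psi_D$ a.e.\ constant in each $D$.

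The sum of the coordinates of $\psi$ differs from $\chi_E$ by a constant modulo $2$. Hence each level set $K$ of $\psi$ is a piece of $E$ or of $E^c$, and both $E$ and $E^c$ are stable. Near $p_i$, the function $\psi$ takes two values differing by $e_i$. So the values taken on subsets of $B_{1/2}$ of positive measure affinely span $(\Z/2)^k$, and there are at least $k+1$ of them.

Each corresponding level set either fills $B_{1/2}$ or has a point of its reduced boundary there. By Proposition~\ref{P:dens}, in both cases $\Per(K,B_{3/4})+|K\cap B_{3/4}|\ge c$. At most two level sets are present in each $D$. Summing over $K$, we conclude that
\[
c(k+1)\le2\Per(E,B_{3/4})+|B_{3/4}|\le C(1-s)^{-1/2}.\qquad\qed
\]

\section{The sharp threshold and Proof of Theorem~\ref{T:sharp}}\label{S:sharp}
We drop the index $j$. Constants may depend on $u$, on the domains and on the test functions.

\subsection{Existence below the threshold}
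Assume $\beta<\Lambda/\pi^2$. Then $1-s\le Ch^2$, so $h^{1-s}\to1$. Choose $\Lambda'<\Lambda$ and $\varepsilon>0$ such that $\Lambda'h^2/(1-s)\ge(1+2\varepsilon)\pi^2$ for large $j$. Fix $U\Subset U'\Subset\Omega_0\Subset\Omega_1\Subset\Omega_2\Subset\Omega$.

\emph{Step 1: a strict supersolution.} Test \eqref{Lambda} with $\phi\,g(u)$ and let $g^2$ concentrate at a value $t$. By the coarea formula, $\cL-\Lambda\rho^2$ is nonnegative on the leaf $\{u=t\}$. The leaf has no compact components, so the equation $\cL\phi_t=\Lambda\rho^2\phi_t$ has a positive solution on it \cite{FCS}. A smooth extension of $\phi_t$ satisfies $\phi_t>0$ and $\cL\phi_t>\Lambda'\rho^2\phi_t$ at the points of $\overline{\Omega_2}$ where $u$ is close to $t$. Multiplication by a function of $u$ commutes with $\cL$. Hence a partition of unity in $t$ gives a smooth $\phi$ with
\[
\phi>0\qquad\text{and}\qquad\cL\phi>\Lambda'\rho^2\phi\qquad\text{on }\overline{\Omega_2}.
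\]

\emph{Step 2: the barriers.} Apply Section~\ref{S:exist} to $E=\{x\in\Omega:\sin(\pi u(x)/h)>0\}$, with $\delta=ch$, with this $\phi$, and with $\tau=\xi h$, where $|\xi|\le\xi_0$ and $\xi_0$ is small. Dilate by $1/h$ around the point $p$ of Lemma~\ref{L:exp}. Along any sequence for which $x$ and $\xi$ converge, $G$ tends to $\{t<0\}$, where $t$ is the coordinate along $\nu(x)$. Likewise $E^\tau$ tends to $\{t\in P\}$, where
\[
P=\bigcup_{m\in\Z}\big((2m-1)g-2a,\,2mg\big),\qquad g=\frac1{\rho(x)},\qquad a=\xi\phi(x).
\]
The dilated integrand in \eqref{exp} vanishes on a fixed ball, so dominated convergence applies. We have $\int_{\R^{n-1}}(t^2+|z|^2)^{-(n+1)/2}dz=\omega t^{-2}$ and
\[
\int_\R\frac{\chi_{(-\infty,0)}-\chi_P}{t^2}\,dt=\sum_{m\ge1\text{ odd}}\Big(\frac1{mg+2a}-\frac1{mg-2a}\Big)=-\frac\pi{2g}\tan\frac{\pi a}g.
\]
Therefore, uniformly in $p$ and $\xi$,
\[
\frac h\omega H_s[E^{\xi h}](p)=\frac{h^2}{1-s}\,\xi\big(\cL\phi+O(h)\big)-\pi\rho\tan(\pi\rho\,\xi\phi)+o(1).
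\]
For $0<\xi\le\xi_0$ and $\xi_0$ small, the right side is at least $\varepsilon\pi^2\rho^2\phi\,\xi-o(1)$. The case $\xi<0$ is symmetric. So Proposition~\ref{P:barrier} applies with $\tau_0=\xi_0h$ and some $\tau_1=o(h)$. It gives a stable set $F$ whose boundary in $U'$ is the normal graph of a smooth $f$ over $\Sigma_j$, with $|f|=o(h)$ and $|\nabla f|\le C$.

\emph{Step 3: the sets fill the foliation.} By the coarea formula, \eqref{fill} holds for $\Sigma_j$. It thus suffices to show that $h\int_{\Sigma_j\cap U}|\nabla f|^2\to0$. Let $0\le\eta\in C_c^\infty(U')$ equal $1$ near $\overline U$. Since $\Per(F,U')\le C/h$, formulas \eqref{Q}, \eqref{Sbound} and \eqref{interp} give
\[
\iint\eta(x)\eta(y)|\nu_F(x)-\nu_F(y)|^2k_s\,d\sigma\,d\sigma=\sum_{i=1}^nS_F(\eta e_i)-Q(\eta)\le\frac C{(1-s)h}.
\]
Cover $\Sigma_j\cap U$, with bounded overlap, by coordinate cubes $q$ of side $\varrho=\sqrt h$. On each cube, $|\nabla f(x)-\nabla f(y)|$ is at most $C|x-y|$ plus $C$ times the distance between the corresponding normals of $F$. The mean of $\nabla f$ on $q$ is $O(h/\varrho)$. We now apply to $v=\nabla f$ the fractional Poincar\'e inequality of \cite{BBM},
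\[
\int_q|v-v_q|^2\le C(1-s)\varrho^{1+s}\iint_{q\times q}\frac{|v(x)-v(y)|^2}{|x-y|^{n+s}},
\]
where $v_q$ is the mean of $v$. Summing over $q$, we get $h\int_{\Sigma_j\cap U}|\nabla f|^2\le C\varrho^{1+s}+Ch^2/\varrho^2\to0$. This proves (i).

\subsection{Instability above the threshold}
Let $F=F_j$ be as in (ii). Proposition~\ref{P:per} and \eqref{fill} give $1-s\le Ch^2$, so again $h^{1-s}\to1$. Since $\Lambda\ge0$, we may pass to a subsequence and assume that $(1-s)/h^2\to\beta\in(0,\infty)$.

For $0\le\phi\in C_c^\infty(\Omega)$ put $v=\phi N\cdot\nu$ on $\partial F$, and
\[
\mathcal I(\phi)=\iint_{\{v(x)v(y)<0\}}|v(x)v(y)|\,k_s\,d\sigma\,d\sigma.
\]
By \eqref{Q} and stability,
\begin{equation}\label{key}
4\mathcal I(\phi)=Q(v)-Q(|v|)\le S_F(\phi N)\le\frac C{(1-s)h}\le Ch^{-3}.
\end{equation}
We compare $\mathcal I(\phi)$ and $S_F(\phi N)$ by slicing with lines.

Let $d\ell=dz\,de$ be the measure on oriented lines $\ell=z+\R e$, where $e\in\Sph$ and $z\in e^\perp$. A \emph{crossing} is a point of $\ell\cap\partial F$; only those in a fixed compact subset of $\Omega$ will matter. For a.e.\ line the crossings are transversal, so the sign of $\nu\cdot e$ alternates. For $g\ge0$, the area formula gives
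\begin{align}
\int\sum_{x\in\ell\cap\partial F}g(x,e)\,d\ell&=\int_{\partial F}\int_{\Sph}g(x,e)|\nu\cdot e|\,de\,d\sigma,\label{crofton}\\
\iint g(x,y)k_s\,d\sigma\,d\sigma&\ge\int\sum_{\substack{x,y\in\ell\cap\partial F\\x<y}}\frac{g(x,y)\,|x-y|^{-1-s}}{|\nu(x)\cdot e|\,|\nu(y)\cdot e|}\,d\ell.\label{BP}
\end{align}
For \eqref{BP}, use polar coordinates centered at $x$ and then \eqref{crofton}. The \emph{measure} of a family of crossings is the integral of their number with respect to $d\ell$.

By \eqref{fill}, there are $\theta_j\to0$ such that the crossings with $|\nu-N|>\theta_j$ and $|\nu+N|>\theta_j$ have measure $o(1/h)$. Call these crossings \emph{bad} and the others \emph{good}. Set $\gamma(x,e)=|N(x)\cdot e|$, and fix $\theta>0$. Suppose that $x$ and $y$ are good, $\gamma(x,e)\ge\theta$, $|x-y|=O(h)$, and $y$ is the $m$-th crossing after $x$, with $m$ odd. Then $N\cdot\nu$ has opposite signs at $x$ and $y$. So, when \eqref{BP} is applied to $\mathcal I(\phi)$, this pair contributes
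\begin{equation}\label{pair}
\big(\phi(x)^2\gamma(x,e)^{-2}+o(1)\big)\,|x-y|^{-1-s}.
\end{equation}

\emph{Step 1: the second variation.} Call a crossing \emph{crowded} if another one lies within distance $h^2$. We claim that the crowded crossings have measure $o(1/h)$. Those that are bad or adjacent to a bad one have measure $o(1/h)$. The good ones with $\gamma<2\theta$ have measure at most $C\theta/h$. For the rest, apply \eqref{pair} and \eqref{key} with a test function equal to $1$ on the relevant compact set; their measure is at most $Ch^{2(1+s)}h^{-3}=o(1/h)$. As $\theta$ is arbitrary, the claim follows.

Let $X=\phi N$. By \eqref{change}, $S_F(X)=\iint_{F\times F^c}\Psi k_s$, where $\Psi=\partial_t^2G_t|_{t=0}$ is bounded and vanishes unless $x$ or $y$ lies in $\spt X$. Moreover,
\[
\Psi(x,x+re)=\Psi_0(x,e)+O(r)+O(1-s),\qquad\Psi_0(x,e)=\partial_t^2\big|_{t=0}\big(J_t(x)^2|D\Phi_t(x)e|^{-n-1}\big).
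\]
By the translation estimate, the pairs with $|x-y|>h^2$ contribute $O(h^{-1}\log(1/h))$. We slice the remaining pairs by lines, on which the kernel becomes $|x-y|^{-1-s}$. Each such pair straddles a crossing $p$ with $\nu\cdot e>0$. If $p$ is not crowded, the pairs straddling it contribute
\[
(\Psi_0(p,e)+o(1))\int_0^{h^2}r^{-s}\,dr=\frac{\Psi_0(p,e)+o(1)}{1-s}.
\]
If $p$ is crowded, they contribute at most $C/(1-s)$ in absolute value. Since $\Psi_0$ is even in $e$, formulas \eqref{crofton} and \eqref{fill} give
\[
(1-s)h\,S_F(X)\longrightarrow\frac12\int_\Omega\rho\int_{\Sph}\Psi_0\,|N\cdot e|\,de\,dx.
\]
For a matrix $T$ with determinant $J>0$, the substitution $e\mapsto Te/|Te|$ shows that
\[
\frac12\int_{\Sph}J^2|Te|^{-n-1}|N\cdot e|\,de=\omega J\,|(T^{-1})^{\mathsf t}N|.
\]
The right side is $\omega$ times the area Jacobian of $T$ on $N^\perp$. The coarea formula and the classical second variation formula on each leaf now yield
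\begin{equation}\label{limS}
(1-s)h\,S_F(\phi N)\longrightarrow\omega\int_\Omega\rho\,(|\nabla^T\phi|^2-|A|^2\phi^2)\,dx.
\end{equation}

\emph{Step 2: the interaction.} Fix a continuous function $w(x,e)$ with compact support in $\{\phi>0,\ \gamma>0\}$ and $0\le w\le\phi^2/\gamma^2$. Fix also an odd $m\ge1$. For a crossing $x$ with $w(x,e)>0$, let $d\in(0,\infty]$ be the distance to the $m$-th crossing after it, and put
\[
b=\frac{mh}{\rho\gamma},\qquad d'=\min\{d,3b/2\},\qquad q=3b^{-2}-2b^{-3}d'.
\]
Then $0\le q\le Ch^{-2}$, and $q=0$ unless $d<3b/2$. By convexity, $q\le d^{-2}$. Hence $d^{-1-s}\ge q^{(1+s)/2}\ge(1-o(1))q$.

Let $Y=\iint w\rho^3\gamma^3\,dx\,de$. By \eqref{crofton} and \eqref{fill},
\[
\int\sum_x3wb^{-2}\,d\ell=\frac{3Y+o(1)}{m^2h^3}.
\]
The segments $[x,x+d'e]$ have length $O(h)$ and cover almost every point of $\ell$ at most $m$ times. By the uniform continuity of $w\rho^3\gamma^3$,
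\[
\int\sum_x2wb^{-3}d'\,d\ell\le\frac{2Y+o(1)}{m^2h^3}.
\]
So $\int\sum_xwq\,d\ell\ge(Y-o(1))m^{-2}h^{-3}$. The pairs containing a bad crossing account for only $o(h^{-3})$ of this quantity.

Different values of $m$ correspond to different pairs. Summing \eqref{pair} over finitely many odd $m$, and then letting their range increase, we get $\liminf h^3\mathcal I(\phi)\ge Y\sum_{m\text{ odd}}m^{-2}=\pi^2Y/8$. Finally let $w$ increase to $\phi^2/\gamma^2$. Since $\int_{\Sph}\gamma\,de=2\omega$,
\begin{equation}\label{limI}
\liminf4h^3\mathcal I(\phi)\ge\pi^2\omega\int_\Omega\rho^3\phi^2\,dx.
\end{equation}

\subsection{Conclusion of the Proof of Theorem~\ref{T:sharp}}
Multiply $4\mathcal I(\phi)\le S_F(\phi N)$ by $(1-s)h=(\beta+o(1))h^3$. By \eqref{limS} and \eqref{limI},
\[
\pi^2\beta\int_\Omega\rho^3\phi^2\,dx\le\int_\Omega\rho\,(|\nabla^T\phi|^2-|A|^2\phi^2)\,dx.
\]
The infimum in \eqref{Lambda} may be restricted to $\phi\ge0$. Hence $\pi^2\beta\le\Lambda$, which is (ii). \qed

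\appendix
\section{Parallel hyperplanes and Proof of Corollary~\ref{C}}
Let $u=x_n$ and $\Omega=D\times(0,1)$, where $D\subset\R^{n-1}$ is a bounded domain. Then $\Lambda$ is the first Dirichlet eigenvalue $\lambda_1(D)$. By Theorem~\ref{T:sharp}, the critical mean spacing for horizontal sheets is asymptotically $\pi\sqrt{(1-s)/\lambda_1(D)}$.

\begin{proof}[Proof of Corollary~\ref{C}]
(a) Apply Theorem~\ref{T:exist} to the hyperplanes $\{x_n=ia/k\}$, $1\le i\le k$, with $\delta=a/(2k)$ and $a$ a small dimensional constant. We obtain $k$ disjoint graphs $x_n=g_i(x')$ with $|g_i|\le2a$ and $|\nabla g_i|\le C$, where $C$ does not depend on $a$. For small $a$, the function $|x'|^2+g_i^2$ is less than $1$ when $|x'|\le1/2$ and is radially increasing when $|x'|\ge1/2$. So each graph meets $B_1$ in a connected set, and it also meets $B_{1/2}$.

(b) Choose $R\in(7/4,2)$ such that $\partial B_R$ is transversal to $\Sigma$. By the strict monotonicity of the first eigenvalue, $\cL$ is positive on $\Sigma\cap B_R$ with Dirichlet conditions. The implicit function theorem gives, for small $|t|$, minimal normal graphs $f_t$ over $\Sigma\cap\overline{B_R}$ with $f_0=0$ and boundary value $t$. By the maximum principle, $\partial_tf_t\ge c>0$. These graphs are stable, since each carries a positive Jacobi field.

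Take the graphs with $t=iT\sqrt{1-s}$, $1\le i\le k$, where $T$ is a large constant; they exist if $c_\Sigma$ is small. In $B_{7/4}$ their union bounds a set, is $cT\sqrt{1-s}$-separated, and has uniformly bounded curvature and area per component. It remains to apply Theorem~\ref{T:exist} with radii $1$, $5/3$ and $7/4$.
\end{proof}

\end{document}
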